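# Explicit Expanding Expanders with Optimal Cost and Near-Optimal Expansion at Every Scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dinitz, Schapira and Valadarsky asked for explicit $d$-regular expanders that grow one vertex at a time with few edge changes. They obtained edge expansion about $d/3$ with $5d/2$ changes per step. For every $\varepsilon>0$ and every large even $d$, we construct such a sequence with exactly $3d/2$ changes per step, the least possible. In the $n$-vertex graph, every set $S$ has at least $(1-\varepsilon)n(1-e^{-d|S|/n})$ neighbors and at least $(1-\varepsilon)d|S|(1-|S|/n)$ outgoing edges. Both bounds are asymptotically optimal at every set size. In particular, the graphs are lossless vertex expanders throughout their growth. Neighbors and updates can be computed in time $\mathrm{polylog}(n)$.

## 1 Introduction

A network that is enlarged one machine at a time should remain well connected without being rebuilt. Motivated by datacenters, Dinitz, Schapira and Valadarsky [DSV] studied sequences of $d$-regular expanders in which each graph has one more vertex than the last. The *expansion cost* of a sequence is the largest number of edges inserted or deleted in one step. Their main theorem gives explicit multigraphs with edge expansion $d/3-O(\sqrt{d\log^3d})$ and cost $5d/2$. They noted that the cost is always at least $3d/2$, and asked for better bounds and for the tradeoff between cost and expansion.

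One way to strengthen their theorem is to bound eigenvalues. However, even a nearly optimal eigenvalue guarantees only about $d|S|/2$ neighbors for a small set $S$ [Kah], half of what a random graph provides. We work with cuts and neighborhoods directly. For large $d$ we show that there is asymptotically no tradeoff: the minimum cost is compatible with the best possible edge and vertex expansion, for sets of all sizes at once.

### 1.1 Our Results and Techniques

Let $N(S)$ be the set of vertices with a neighbor in $S$. It may intersect $S$.

**Theorem 1.1.** *For every $\varepsilon\in(0,1)$ there are $\eta>0$ and $d_0$ such that, for every even $d\ge d_0$, there are loopless $d$-regular multigraphs $G_n$ on $[n]$, for all $n\ge d/2+1$, with the following properties.*

1. *The expansion cost is exactly $3d/2$.*
2. *Every $S\subseteq[n]$ satisfies $|E(S,\bar S)|\ge(1-d^{-\eta})\,d|S||\bar S|/n$. In particular, the edge expansion is at least $(1-d^{-\eta})d/2$.*
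3. *Every $S\subseteq[n]$ satisfies $|N(S)|\ge(1-\varepsilon)\,n\,(1-e^{-d|S|/n})$.*
4. *For fixed $\varepsilon$ and $d$, a deterministic algorithm lists the neighbors of a given vertex of $G_n$ in time $\mathrm{polylog}(n)$.*
5. *All but finitely many $G_n$ are simple.*

Parts 1 and 2 improve both parameters of [DSV]. Part 3 implies $|N(S)|\ge(1-2\varepsilon)d|S|$ whenever $|S|\le\varepsilon n/d$, and it remains asymptotically optimal for larger sets (Proposition 5.5). We do not obtain a near-Ramanujan eigenvalue bound, and the lower-order term in part 2 is larger than such a bound would give.

Each vertex receives a permanent position on each of $d/2$ circles and is joined to its predecessor and successor on each. This makes the cost $3d/2$. The circles are divided into $k$ colors. Coarse positions come from cosets in a finite group, with one subgroup per color, and fine positions come from a table of constant size.

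For a suitable constant $r$, any $r$ of the subgroups generate a group of bounded size, while any $r+1$ generate the whole group and mix it rapidly. Thus each of the first $r$ orders of inclusion–exclusion for $|N(S)|$ splits into problems of bounded size, which one random table solves simultaneously. Rapid mixing shows that $S$ looks evenly spread in most colors. As the graph grows we move up a tower of groups. Only the latest two generations of vertices need this analysis, because each older vertex has nearly $d$ neighbors that it shares with no other old vertex.

### 1.2 Related Work

The closest work after [DSV] is that of Cohen and Cohen [CC]. Using weighted partial lifts, they construct expanding expanders whose spectral expansion is optimal up to a polylogarithmic factor and whose number of edge updates is optimal up to a constant. They also prove the existence of nearly Ramanujan sequences. Without the growth requirement, near-Ramanujan and Ramanujan graphs can be constructed in every fixed degree [MOP, Alo21, OAI].

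Explicit one-sided lossless expanders are due to Capalbo, Reingold, Vadhan and Wigderson [CRVW]. Hsieh, Lubotzky, Mohanty, Reiner and Zhang [HLMRZ] gave the first explicit constant-degree lossless vertex expanders, and a strongly explicit variant appears in [AIRT]. These two theorems concern sets below a small constant density and give no bound on expansion cost. To our knowledge, Theorem 1.1 gives the first explicit lossless expanders of bounded expansion cost.

Several of our ingredients are borrowed. Growing a network along random Hamilton cycles is due to Law and Siu [LS]. Combining a constant-size random gadget with an expanding base, and separating heavy from light neighborhoods, follows [Gol, CRT, HMMP, HLMRZ]. High-dimensional expanders serve as such a base in [HLMOZ]. Our groups are of the kind used by Ershov and Jaikin-Zapirain [EJ] and by Kaufman and Oppenheim [KO], and Lemma 2.1 is a version of their angle estimates. Lemma 2.2 adapts the proof of Shearer's inequality.

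## 2 Preliminaries: Expansion Cost and a Tower of Groups

**Expansion.** Edges are counted with multiplicity. The edge expansion of a graph is the minimum of $|E(S,\bar S)|/|S|$ over $1\le|S|\le n/2$. The expansion cost is $\max_n|E(G_n)\triangle E(G_{n+1})|$. We write $\psi(t)=n(1-e^{-dt/n})$.

**Parameters.** Put $\alpha=2+\ln(2/\varepsilon)$. Choose an even $r\ge2$ such that $\varepsilon'=(2\alpha)^r/(r+1)!$ is at most $\varepsilon/(4+4\alpha)$. Let $d$ be sufficiently large, and set
$$k=\lfloor d^{1/(8r)}\rfloor,\qquad L=\binom kr,\qquad \xi=k^{-1/3},\qquad \theta=d^{-20},\qquad p_0=d^{-50r}.$$
Next take a power $q$ of $4$, sufficiently large in terms of $d$. Finally take a multiple $b$ of $L$, sufficiently large in terms of $q$. Set
$$Q=q^{L^2},\qquad\lambda=4L^2q^{-1/2},\qquad B=q^{Lb-b/L},\qquad m=B^{20}.$$
Constants in $O(\cdot)$ depend only on $\varepsilon$. Those in $O_*(\cdot)$ and $\Omega_*(\cdot)$ may also depend on $d$ and $q$. The notation $o(\cdot)$ refers to $B\to\infty$ with $d,q$ fixed, uniformly in $n$ and $S$.

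**The groups.** Index rows and columns by $\mathbb Z/L$. Let $\Gamma_s$ be the group of $L\times L$ matrices over $\mathbb F_q[z]/(z^{sb+1})$ with determinant $1$ and constant term $I$, in which the coefficient of $z^e$ is supported on the entries $(a,a+e)$. The group $\Gamma_0$ is trivial.

The $j$th *slice* of a matrix consists of its coefficients of $z^e$ for $(j-1)b<e\le jb$. The $j$th *digit* is this slice without the entries $(L,L)$. There are $B$ possible digits and at most $B^2$ possible slices. The determinant condition determines the omitted entry uniquely, so the digits identify $\Gamma_s$ with $[B]^s$. The reduction $x\mapsto\bar x$ from $\Gamma_s$ to $\Gamma_{s-1}$ forgets the last digit.

Let $X_a=\{I+tz\,e_{a,a+1}:t\in\mathbb F_q\}$. For $A\subseteq\mathbb Z/L$ let $K_A=\langle X_a:a\notin A\rangle$. If $A\ne\emptyset$, a cyclic relabeling makes $K_A$ upper unitriangular, with entry $(a,a')$ a scalar multiple of $z^{a'-a}$. Its elements then have degree less than $L$, it embeds in $\Gamma_1$, and its order is a power of two not exceeding $Q$.

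Let $P_A$ average a function on $\Gamma_s$ over the cosets $xK_A$. Norms and means on $\Gamma_s$ use the uniform probability measure.

**Lemma 2.1.** *We have $P_\emptyset f=\mathbb Ef$, and $\|P_AP_{A'}-P_{A\cap A'}\|_{2\to2}\le\lambda$ for all $A,A'$.*

*Proof.* We first show that the $X_a$ generate $\Gamma_s$. It suffices to produce, for each $e\ge1$, elements $I+z^eY+\cdots$ for all $Y$ supported on the entries $(a,a+e)$, with $Y$ traceless if $L\mid e$. Products add leading coefficients and commutators bracket them. Induct on $e$. If $L\nmid e-1$, the brackets $[te_{a,a+1},e_{a+1,a+e}]$ span the required space. If $L\mid e-1$, use $[e_{aa}-e_{a'a'},te_{a,a+1}]=te_{a,a+1}$ with $a'\notin\{a,a+1\}$.

Let $\pi_a$ average over $X_a$. Two distinct groups $X_a,X_{a'}$ commute or generate a Heisenberg group. In a nonlinear irreducible representation of the latter, their fixed spaces are spanned by a constant function and a point mass on $\mathbb F_q$. Hence $\pi_a\pi_{a'}$ is within $q^{-1/2}$ of the projection onto the common fixed space. Put $D_a=I-\pi_a$. Decomposing a pair of projections into blocks of dimension at most two gives
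$$\|[\pi_a,\pi_{a'}]\|\le2q^{-1/2},\qquad D_aD_{a'}+D_{a'}D_a\succeq-q^{-1/2}(D_a+D_{a'}).$$
Thus $\Delta=\sum_{a\notin A\cap A'}D_a$ satisfies $\Delta^2\succeq\Delta/2$. Its kernel is the range of $P_{A\cap A'}$.

Let $\Pi$ be the product of the $\pi_a$ with $a\notin A\cap A'$, with those having $a\notin A$ written first. Commuting $\pi_a$ to the front gives $\|D_a\Pi\|\le2Lq^{-1/2}$. Therefore $\|\Pi-P_{A\cap A'}\|\le2\|\Delta\Pi\|\le\lambda$. Since $P_A\Pi P_{A'}=P_AP_{A'}$, the lemma follows. ∎

Call the elements of $[k]$ *colors*, and identify $\mathbb Z/L$ with the $r$-subsets of $[k]$. For a set $T$ of colors let $A(T)=\{a:T\subseteq a\}$. Abbreviate $K_T=K_{A(T)}$ and $P_T=P_{A(T)}$, and write $K_c,P_c$ when $T=\{c\}$. Note that $A(T)\cap A(T')=A(T\cup T')$, and that $A(T)$ is empty exactly when $|T|>r$.

**Lemma 2.2.** *If $p_0\le p\le1$ and $f:\Gamma_s\to[0,2]$ has mean at most $p$, then $\frac1k\sum_c\|P_cf-\mathbb Ef\|_1\le\xi p$.*

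*Proof.* The function $F=1+(f-\mathbb Ef)/(2p)$ has mean $1$ and values in $[1/2,2/p]$. Write $F_A=P_AF$ and $\phi(A)=\mathbb E[F_A\ln F_A]$, and put $H=F_AF_{A'}/F_{A\cap A'}$. By Lemma 2.1,
$$\mathbb EH=\langle F_A/F_{A\cap A'},\,P_AP_{A'}F\rangle\le1+8\lambda/p^2.$$
Jensen's inequality now gives
$$\phi(A)+\phi(A')-\phi(A\cap A')-\phi(A\cup A')=\mathbb E\big[F_{A\cup A'}\ln(H/F_{A\cup A'})\big]\le8\lambda/p^2.$$
Adding the elements of $A$ in increasing order, we get $\phi(A)\le\sum_{a\in A}(\phi([a])-\phi([a-1])+8\lambda/p^2)$. Each $a$ lies in exactly $r$ of the sets $A(\{c\})$, so $\sum_c\phi(A(\{c\}))\le r\ln(2/p_0)+1$. Pinsker's inequality $\|F_A-1\|_1^2\le2\phi(A)$ bounds the required average by $O(p\sqrt{(\ln d)/k})\le\xi p$. ∎

## 3 Construction and Some Observations

Take $d/2$ copies of $\mathbb R/\mathbb Z$, called *circles*, and color them so that each color has at most $d/k$ circles.

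1. **Vertices.** *Generation* $s\ge0$ is $V_s=\Gamma_s\times[m]$. The vertex $(x,j)$ lies *above* $x$ and above $\bar x$. Insert vertices in order of generation, then $j$, then the first digit of $x$, then its last digit, then its other digits. For every integer $s$ put $M_s=mB^s$ and $\delta_s=1/(\sqrt B\,M_s)$.

2. **Intervals.** Consider a circle of color $c$. For $s\ge1$, represent each coset $xK_c$ in $\Gamma_s$ by its element with the least first digit. Assign to the cosets, in lexicographic order of representatives, consecutive half-open intervals of length $\ell_s=|K_c|/B^s$, starting at $0$. These are the *level-$s$ intervals*. Level $0$ has one interval, of length $\ell_0=1$. The interval of $xK_c$ is contained in that of $\bar xK_c$. The vertex $(x,j)\in V_s$ will be placed in the interval of $xK_c$. Its relative position there, in $[0,1)$, is its *offset*.

3. **Anchored positions.** Write $j=i+\tau d/2$ with $1\le i\le d/2$. The vertex $(x,j)$ is *anchored* in circle $i$ and *free* in the other circles. Let $c$ be the color of circle $i$, let $\kappa=|xK_c|$, and let $\chi\in\{0,\dots,\kappa-1\}$ be the rank of $x$ in this coset by first digit. The offset in circle $i$ is
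$$\operatorname{vdC}(t)+\delta_s/\ell_s,\qquad t=\tau\kappa+\big((\chi+\lfloor\tau/B\rfloor)\bmod\kappa\big).$$
Here $\operatorname{vdC}(\sum t_e2^e)=\sum t_e2^{-e-1}$ is the binary van der Corput sequence. As $t<\kappa m$, the position is $\delta_s$ plus a multiple of $1/M_s$.

4. **Free positions.** A point of $\delta_s\mathbb Z$ is *permitted* for generation $s$ if its distance from $\delta_{s-1}\mathbb Z$ exceeds $9d/M_s$ and its distance from $\delta_{s-2}\mathbb Z$ exceeds $9d/M_{s-1}$. This excludes an $O_*(B^{-1/2})$ fraction of the grid points in each level-$s$ interval. Free vertices take permitted positions.

5. **The table.** For $s\ge1$, the *label* of $(x,j)\in V_s$ consists of $s\bmod2$, the first and last digits of $x$, and $j$. The vertices of $V_0$ have $m$ separate labels. In each circle, the anchored offset or the set of permitted offsets depends only on the label. A *table* specifies an offset of this kind and a tie-breaking key for every label and circle.

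6. **Edges.** In each circle, sort the first $n$ vertices by position and then by key, and join cyclically consecutive ones. The union of these $d/2$ Hamilton cycles is $G_n$.

Positions of generation $s$ lie in $\delta_s\mathbb Z\setminus\delta_{s-1}\mathbb Z$, so only vertices of the same generation can be *tied*, that is, have equal positions.

Time $n$ belongs to *stage* $s$ if the $n$th vertex is in $V_s$. The vertices of $G_n$ in generations $s-1$ and $s$ are then *young*, and the others are *old*. Throughout, $g$ denotes a nonnegative member of $\{s-1,s\}$. Put $\rho=8d/2^{\lfloor\log_2n\rfloor}$. Then $8d/n\le\rho\le16d/n$, and $\rho\le8d/M_{s-1}$ if $s\ge1$.

**Lemma 3.1.** *The following hold for every table.*

*(a) In each circle, adjacent vertices are at distance at most $\rho$. Anchored vertices of one young generation are at least $d/(8n)$ apart.*

*(b) At most $2n/B^g$ young vertices lie above any element of $\Gamma_g$.*

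*(c) Let $s\ge1$ and $x\in\Gamma_{s-1}$. Among the young vertices above $x$ that are of generation $s$ or are anchored in circle $i$, at most $(2n/B^{s-1})\,\ell_s/\ell_{s-1}$ lie in any one level-$s$ interval of that circle.*

*Proof.* (a) The first $t$ van der Corput points have cyclic gaps between $1/(2t)$ and $2/t$. The indices in use in generation $g$ are less than $4n\ell_g/d$, which gives the separation. If $s\ge1$ and $n\le4M_{s-1}$, then generation $g=s-1$ uses all indices below $n\ell_g/(4d)$ in every interval. Otherwise generation $g=s$ does. So the gaps are at most $8d/n$.

(b) The numbers of generation-$s$ vertices above two elements of $\Gamma_s$ differ by at most one, and generation $s-1$ is complete.

(c) The $B$ preimages of $x$ are divided equally among the $\ell_{s-1}/\ell_s$ subintervals, since the kernel of reduction acts transitively on the preimages and on the corresponding cosets. The subinterval of an anchored vertex $(x,j)$ is determined by $t\bmod B$, and this residue is equidistributed as $\tau$ runs through each successive block of $\kappa B$ values. So each subinterval gets at most $m\ell_s/\ell_{s-1}$ such vertices. Add the two counts, as in (b). ∎

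For $s\ge1$, call a young vertex a *guard* if its anchored position is within $\rho$ of $\delta_{s-2}\mathbb Z$.

**Lemma 3.2.** *If a young vertex is free in a circle, its two neighbors there are young and lie in its level-$s$ interval. A young vertex has at most one edge to the old vertices, and has none unless it is a guard. Two old vertices can be adjacent in a circle only if they are tied there.*

*Proof.* Stage $0$ is trivial. For $s\ge1$, the grid $\delta_{s-2}\mathbb Z$ contains all old positions and all endpoints of level-$s$ intervals. It contains no young position, its spacing exceeds $2\rho$, and free young vertices are farther than $\rho$ from it. Apply Lemma 3.1(a). ∎

For $1\le|T|\le r$, a *region* of level $g$ and colors $T$ is the set $R$ of young vertices above one coset $xK_T\subseteq\Gamma_g$. Its *nominal size* is $\nu=n|xK_T|/B^g$. Thus $|R|\le2\nu$, and $B^{19}\le\nu\le B^{22}$ if $s\ge1$.

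*The vertices of a region have distinct labels.* Indeed, distinct elements of a coset have distinct first digits, and an element of $\Gamma_s$ is determined by its reduction and its last digit.

For a set $S$ of young vertices, let $f^S_g(x)$ be $B^g/n$ times the number of vertices of $S$ above $x\in\Gamma_g$. This function has values in $[0,2]$ and mean at most $|S|/n$.

## 4 Analysis: Expansion Cost and the Choice of the Table

**Theorem 4.1.** *Parts 1 and 4 of Theorem 1.1 hold for every table with distinct keys.*

*Proof.* An insertion removes one edge from each cycle and adds two edges at the new vertex. This makes exactly $3d/2$ changes.

Only the order of the keys matters, so the table has constant size and can be stored in the algorithm. Stage $0$ has constant size. In stage $s\ge1$, the points within $\rho$ of a given vertex meet at most two intervals of each level $0,\dots,s$. Each such interval holds at most $Qm$ vertices of the corresponding generation. Their indices and positions are found by arithmetic on polynomials of degree $O_*(\log n)$. Sorting those of index at most $n$ gives the two neighbors. The neighbors of the newest vertex also describe the update. ∎

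### 4.1 A Random Table

Let $\Pr$ be the distribution in which free offsets are uniform on their permitted sets, keys are uniform in $[0,1]$, and all choices are independent. Under $\Pr$, a free vertex of generation $g$ falls in a given arc of length $a$ with probability at most
$$(1+o(1))(a+\delta_g)/\ell_g.\tag{1}$$

We condition this distribution to remove parallel edges. Two distinct labels of positive generations, with offsets $y,y'$ in some circle, are *close* there if one of $y-y'$, $By-y'$, $y-By'$ is within $B^2/m$ of an integer. Let $\Pr'$ be $\Pr$ conditioned on no two labels being close in two circles.

**Lemma 4.2.** *The distribution $\Pr'$ is well defined. If an event $\mathcal E$ depends on the entries of $t$ labels, then $\Pr'[\mathcal E]\le e^{tB^{-13}}\Pr[\mathcal E]$. In particular, $\Pr'[\mathcal E]\le e^{3B^9}\Pr[\mathcal E]$ for every $\mathcal E$.*

*Proof.* We use the following form of the local lemma [HSS]. Consider bad events determined by independent variables, and write $\sim$ for sharing a variable. Suppose that numbers $x_{\mathcal A}\in[0,1)$ satisfy $\Pr[\mathcal A]\le x_{\mathcal A}\prod_{\mathcal A'\sim\mathcal A}(1-x_{\mathcal A'})$ for every bad event $\mathcal A$. Then all bad events are avoided with positive probability. Conditioning on this multiplies the probability of any $\mathcal E$ by at most $\prod_{\mathcal A\sim\mathcal E}(1-x_{\mathcal A})^{-1}$.

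Take one bad event for each pair of labels and pair of circles. If at least one of two labels is free in a circle, they are close there with probability $O(B^2/m)$. A label anchored in a circle is close to only $O_*(B^4)$ others anchored there, since for each choice of parity and digits the anchored offsets are $\Omega_*(1/m)$ apart. The bad events involving one label therefore have total probability
$$O_*\big(B^2m\,(B^2/m)^2+B^4\cdot B^2/m\big)=O_*(B^{-14}).$$
Take $x_{\mathcal A}=2\Pr[\mathcal A]$. For the last assertion, there are at most $3B^{22}$ labels. ∎

We will require five properties, (P1)–(P5), of the table. In stages $s\ge1$ all five are *local* in the following sense. An instance is attached to a time $n$ and an element $x\in\Gamma_s$. It concerns only the young vertices above the cosets $\bar xK_T$ with $1\le|T|\le r$: their labels and keys, their division into regions, and their positions relative to level-$(s-1)$ intervals. Its other parameters are at most a choice of colors and circles, an index $j\le m$, the number $\rho B^s$, and an integer threshold at most $B^{22}$.

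**Lemma 4.3.** *Over all stages $s\ge1$, the instances of these local properties give at most $B^{100}$ distinct events in the space of tables.*

*Proof.* Suppose $s\ge4$. The relevant elements of $\Gamma_s$ are $xyw$, with $y$ in the kernel of reduction and $w$ in some $K_T$. Here $y=I+z^{(s-1)b}Z$, where $Z$ has terms of degrees $1,\dots,b$. The determinant condition is $\operatorname{tr}Z=0$, so the set of possible $Z$ does not depend on $s$.

Since $\deg w<b$, slices $1,s-1,s$ of $xyw$ are determined by $Z$, $w$ and slices $1,s-2,s-1,s$ of $x$. Those four slices and the parity of $s$ therefore determine all relevant labels. They also determine the place of each relevant level-$s$ interval in its parent, which is the last digit of its representative. This gives $O(B^8)$ cases, including those with $s\le3$.

The label of the $n$th vertex determines which relevant vertices are present, except for the $O_*(1)$ that have this same label. This contributes a factor $O_*(B^{22})$. The other parameters contribute $O_*(B^{42}\log B)$. ∎

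It thus suffices to show that each instance fails with $\Pr'$-probability $O_*(B^{-150})$. Stage $0$ is unaffected by the conditioning. Its total failure probability will be bounded directly, and is less than $1/2$ for our parameters. Consequently, **one table satisfies (P1)–(P5) at all times**. We use such a table.

### 4.2 Old Vertices

* **(P1)** Each vertex is tied in at most $300$ of its free circles. No two vertices of $V_0$ are tied in two circles.
* **(P2)** For $s\ge1$, each young vertex has a guard as a neighbor in at most $300$ of its free circles.

To bound the failure probabilities, fix a vertex $u$ and one of its free circles. Its interval has $\Omega_*(m\sqrt B)$ permitted points and $O_*(m)$ vertices of its generation. So the expected number of vertices tied with $u$ is $O_*(B^{-1/2})$.

By Lemma 3.1(a), only $O(1)$ anchored young vertices are within $\rho$ of any grid point. Hence $O_*(B^{-g}/\delta_{s-2})$ guards of generation $g$ lie above any element of $\Gamma_g$. A free vertex of generation $s-1$ enters a given level-$s$ interval with probability $O_*(1/B)$. The expected number of guards in such an interval, anchored or free, is therefore $O_*(B^{-s}/\delta_{s-2})$. Condition on the level-$s$ interval of $u$. The expected number of other guards in it within $\rho$ of $u$ is then
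$$O_*\big((\rho+\delta_{s-1})/\delta_{s-2}\big)=O_*(B^{-1/2}).$$

For either property, sum over $301$ circles and one witnessing vertex in each. Circles are independent under $\Pr$, and each term involves at most $302$ labels. Lemma 4.2 gives failure probability $O_*(B^{-150})$. In generation $0$ we sum this over the $m$ vertices, and a double tie has total probability $O_*(m^2/(m\sqrt B)^2)=o(1)$.

**Lemma 4.4.** *In every stage $s\ge2$, the graph $G_n$ is simple.*

*Proof.* Suppose two young vertices are adjacent in two circles. The first is free in one of these, so they share a region and have distinct labels. As $\rho/\ell_s\le B^2/m$ and $\ell_{s-1}=B\ell_s$, the labels are close in both circles, which is excluded. By Lemma 3.2, any other double edge joins old vertices tied in two circles. This is excluded by the conditioning or, in generation $0$, by (P1). ∎

## 5 Edge and Vertex Expansion Analysis

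We first consider a set $S$ of young vertices, of density $p=|S|/n$. A *dart* is an edge of some circle, directed away from a vertex of $S$ that is free in that circle. There are $(d-2)|S|$ darts. Let $N'(S)\subseteq N(S)$ be the set of their heads.

### 5.1 Small Sets

Two distinct young vertices are *near* in a circle if they lie in the same level-$s$ interval, at distance at most $2\rho$. A *collision* with *ends* $u,u'$ is one of the following:

* a circle $i$ in which $u$ and $u'$ are free and near;
* a vertex $v$ and circles $i\ne i'$ such that $u$ is free and near $v$ in $i$, and $u'$ is free and near $v$ in $i'$. Here $u=u'$ is allowed.

A collision *uses* the two or four (vertex, circle) pairs that define it. Collisions are *disjoint* if they use no common pair. The *level* of a collision is the least generation among its vertices, and its *colors* are those of its circles. It *belongs* to the unique region of that level and those colors that contains its vertices.

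* **(P3)** Let $R$ be a region with at most two colors, and let $S\subseteq R$ have $1\le|S|\le\theta\nu$. There are no $80L^2|S|$ pairwise disjoint collisions that belong to $R$ and have both ends in $S$.

**Lemma 5.1.** *For a given region, (P3) fails with $\Pr'$-probability at most $2\nu^{-8}$.*

*Proof.* Let $R$ have level $g$ and colors $\{c,c'\}$, possibly equal. Fix $S$, and put $\sigma=|S|$, $\mu=\sigma/\nu$ and $f=f_g^S$. We bound the expected number $W$, under $\Pr$, of collisions that belong to $R$ and have ends in $S$.

By (1), a free vertex $u$ is near a given position with probability at most $5\rho/\ell_s$ if $u\in V_s$, and at most $(5\rho+2\delta_{s-1})/\ell_{s-1}$ if $u\in V_{s-1}$. The extra terms $2\delta_{s-1}/\ell_{s-1}$ sum to $2B^{-1/2}$ over the generation-$(s-1)$ vertices of one interval. Also, by (1) and Lemma 3.1, each vertex is near $O_*(1)$ others in expectation. The extra terms thus contribute $O_*(B^{-1/2})\sigma$ to $W$, and nothing in stage $0$. We set them aside.

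The probability that $u$ is near $v$ in circle $i$ is zero unless they lie above the same coset in $\Gamma_g$ for the color of $i$. Otherwise it is now at most $5\rho/\ell_g$, with one exception: $g=s-1$, $u\in V_s$, and $v$ is in $V_s$ or is anchored in $i$. In that case the bound grows by the factor $\ell_{s-1}/\ell_s$, but $v$ must lie in the level-$s$ interval of $u$. By Lemma 3.1(c), our bound on the number of such $v$ shrinks by the same factor. Moreover, $v$ cannot be exceptional for both $(u,i)$ and $(u',i')$, because it has one anchor and the collision has level $s-1$.

It follows that, for fixed $u,u',i,i'$, the vertices $v$ above a given $x\in\Gamma_g$ contribute at most
$$3\cdot\frac{2n}{B^g}\cdot\frac{(5\rho)^2}{\ell_g\ell_g'},$$
where $\ell_g,\ell'_g$ are the interval lengths for $c,c'$. There are at most $n\ell_gP_cf(x)$ choices of $u$ and $n\ell'_gP_{c'}f(x)$ choices of $u'$. Collisions of the second kind therefore contribute at most $d^5\nu$ times the mean of $P_cf\cdot P_{c'}f$ on the coset that defines $R$. This mean is at most $\mu^2+2\lambda\mu$ by Lemma 2.1. It is also at most $Q\mu^2$, since $f\le Q\mu$. Collisions of the first kind contribute at most $d^5\mu\sigma$. Hence
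$$W/\sigma\le d^5\mu+d^5\min(\mu+2\lambda,\,Q\mu)+O_*(B^{-1/2}).$$

Put $\beta=1/(8L^2)$, and recall that $B^{-22}\le\mu\le d^{-20}$. The last term is at most $\mu^\beta$, as is $d^5\mu$. If $\mu<Q^{-2}$, then $d^5Q\mu\le\mu^{1/4}$. Otherwise $2d^5\lambda\le q^{-1/4}\le\mu^\beta$. In both cases $W\le4\mu^\beta\sigma$.

Labels in $R$ are distinct, so disjoint collisions are independent under $\Pr$. By Lemma 4.2, some $t=80L^2\sigma$ disjoint collisions occur with $\Pr'$-probability at most $(2W)^t/t!\le\mu^{10\sigma}$. There are at most $(2e/\mu)^\sigma\le\mu^{-2\sigma}$ sets of size $\sigma$. Finally, $\sum_{1\le\sigma\le\theta\nu}(\sigma/\nu)^{8\sigma}\le2\nu^{-8}$. ∎

For $s\ge1$ this is $O(B^{-152})$. In stage $0$ we have $\nu=n$, and the total failure probability is at most $2k^2\sum_{n\ge d^{20}}n^{-8}<1/10$.

**Lemma 5.2.** *If $p\le p_0$, then $|N'(S)|\ge(1-O(\xi))d|S|$.*

*Proof.* Call a region with at most two colors *heavy* if $|S\cap R|>\theta\nu$. A color is *heavy for $u$ at level $g$* if it is a color of a heavy level-$g$ region containing $u$. We first show that most $u\in S$ have at most $r$ heavy colors at each level.

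Fix $g$ and color sets $T_0,\dots,T_r$, each of size one or two, whose union has more than $r$ colors. Let $U_j=\{x:P_{T_j}f_g^S(x)>\theta\}$, which has density at most $p/\theta$. Suppose that $U=\bigcap_jU_j$ has density greater than $p/d^2$. Put $\zeta=\theta/((r+1)d^2)\ge d^{-23}$. While some coset of some $K_{T_j}$ meets $U$ in positive relative density less than $\zeta$, delete that intersection from $U$. The total density deleted is at most $(r+1)\zeta p/\theta=p/d^2$.

A set $U'$ of density $w>0$ remains, with $P_{T_j}1_{U'}\ge\zeta1_{U'}$ for all $j$. Lemma 2.1 gives
$$\zeta^{r+1}w\le\langle1_{U'},P_{T_0}\cdots P_{T_r}1_{U'}\rangle\le w(w+r\lambda)\le w(d^{20-50r}+r\lambda),$$
a contradiction. So $U$ has density at most $p/d^2$. There are at most $k^{2r+2}\le d$ choices of the sets $T_j$. By Lemma 3.1(b), all but $4|S|/d$ vertices of $S$ have at most $2r$ heavy colors in total.

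Discard every dart whose color is heavy for its tail. This leaves $(1-O(1/k))d|S|$ darts. At each head, pair up the remaining darts, leaving at most one unpaired. Each pair gives a collision with ends in $S$, belonging to a region that is not heavy.

A (vertex, circle) pair is used by at most four of these collisions. So any family of them has a pairwise disjoint subfamily of at least $1/13$ of its size. Each vertex lies in at most $2k^2$ regions with at most two colors. By (P3), the number of pairs is $O(L^2k^2|S|)=O(\sqrt d\,|S|)$. The unpaired darts have distinct heads, which proves the lemma. ∎

### 5.2 Large Sets

Let $Y_i(v)\in\{0,1,2\}$ be the number of darts of circle $i$ with head $v$. We compare these numbers with their averages in an auxiliary experiment.

In each circle, a *class* consists of the free young vertices of one generation $g$ in one level-$g$ interval. Given the table, a *shuffle* permutes the places (positions with keys) within each class uniformly, independently over classes and circles. Write $\hat{\mathbb E}$ for expectation over the shuffle.

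Let $J_c(v)$ indicate that $v$ is the head of a dart of color $c$. Set
$$u_c(v)=\hat{\mathbb E}J_c(v),\qquad \tilde u_c(v)=\min\{u_c(v),2\alpha/k\},\qquad y_c(v)=J_c(v)\,\tilde u_c(v)/u_c(v),$$
with $0/0=0$. For a region $R$ of level $\max(s-1,0)$ and colors $T$, consider the statistics
$$Z=\sum_{v\in R}\prod_{c\in T}y_c(v)\qquad\text{and, if }T=\{c\},\qquad Z=\sum_{v\in R\setminus S}\ \sum_{i\text{ of color }c}Y_i(v).$$
They depend on $S$ only through $S\cap R$.

* **(P4)** For all $S\subseteq R$, these statistics satisfy $|Z-\hat{\mathbb E}Z|\le d^{2/3}(|S|+p_0|R|)$. In stage $0$ this is required only when $|S|\ge p_0n$.

To bound the failure probability under $\Pr$, condition on the unordered set of places of each class in $R$, in the circles with colors in $T$. This fixes the numbers $u_c(v)$ for $v\in R$ and $c\in T$. Since labels are distinct, the actual arrangement is distributed as a shuffle. Expose the places of the vertices of $S$, and then the occupants of the adjacent places. These at most $3d|S|/2$ steps determine $Z$. Two outcomes of one step can be coupled by a transposition, which changes $Z$ by at most $12$.

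Azuma's inequality bounds the failure probability for one set and one statistic by
$$2\exp\big(-d^{1/3}(|S|+p_0|R|)/432\big).$$
We have $\sum_{S\subseteq R}e^{-d^{1/3}|S|/432}\le e^{p_0|R|}$. For $s\ge1$ we have $|R|\ge m$, so the total is at most $4e^{-p_0m}$. This remains negligible after applying Lemma 4.2. In stage $0$, a set of size $\sigma$ matters only when $n\le\sigma/p_0$. The total there is at most
$$2d\sum_{\sigma\ge1}(\sigma/p_0)(e/p_0)^\sigma e^{-d^{1/3}\sigma/432}<1/10.$$

The last property concerns the places themselves. In a circle, a young vertex is of one of three *kinds*: anchored, free of generation $s-1$, or free of generation $s$.

* **(P5)** Let $s\ge1$. In each level-$s$ interval, count the free young vertices according to their generation and the kinds of their left and right neighbors. Each of these $18$ counts is within $B^{18}$ of its expectation under $\Pr$.

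Each count depends on $O_*(m)$ independent entries, and changing one entry changes it by $O(1)$. The bounded differences inequality gives failure probability $\exp(-\Omega_*(B^{16}))$, which also remains negligible under $\Pr'$. This completes the choice of the table.

**Lemma 5.3.** *Let $p\ge p_0$. Let $\omega(y)$ be either $y$ or $\min(y,1)$, and let $\bar\omega(t)$ be $2t$ or $2t-t^2$ respectively. Then*
$$\sum_i\sum_{v\notin S}\big(\bar\omega(p)-\hat{\mathbb E}\,\omega(Y_i(v))\big)_+=O(\xi d|S|).$$

*Proof.* Fix a circle $i$, of color $c$. For a level-$s$ interval $I$, let $F_i(I)$ be the expected number under $\Pr$ of free vertices of $S$ in $I$, divided by $n\ell_s$. We claim that the free young vertices $v\notin S$ satisfy
$$\hat{\mathbb E}\,\omega(Y_i(v))\ge(1-O(d^{-1/2}))\;\mathbb E_I\,\bar\omega(F_i(I)),\tag{2}$$
up to errors whose absolute values sum to $o(n)$. Here $I$ is the level-$s$ interval of $v$ under $\Pr$.

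In stage $0$, at most $4n/d$ vertices are anchored in $i$. So with probability $1-O(1/d)$ the shuffle gives $v$ two free neighbors. They form a uniform pair of other free vertices, and (2) follows with no error term.

Let $s\ge1$. The left side of (2) is a linear combination of the counts in (P5) that concern the class $C$ of $v$. The coefficients lie in $[0,2/|C|]$ and do not depend on the table. Its expectation under $\Pr$ is $\mathbb E_{\Pr}\,\omega(Y_i(v))$. Replacing it by this expectation therefore costs at most $36B^{18}B^s=o(n)$ in total. We now work under $\Pr$.

Call generation $s-1$ *rare* if $M_{s-1}<nB^{-1/4}$. In that case we omit the $o(n)$ vertices $v$ of this generation. Generation $s$, and generation $s-1$ if it is not rare, have grid spacing $o(1/n)$. Condition on $I$ and consider the arc of radius $\sqrt d/n$ about $v$. It lies in $I$ and contains no old vertex. By Lemma 3.1(a), it contains no anchored vertex with probability $1-O(d^{-1/2})$. Fix such a position of $v$.

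Each other free position can be coupled with a uniform real point of its own interval so that, with probability $1-o(1)$, it is that point rounded down to its grid. In either model the arc contains $O_*(1)$ vertices in expectation. A rare generation contributes only $O_*(M_{s-1}(1/n+\delta_{s-1}))=o(1)$ of these. Thus, with probability $1-o(1)$, passing to real points changes neither the vertices in the arc nor their order.

Each real point falls in the arc independently, with probability $o(1)$. Their configuration is therefore within $o(1)$ in total variation of a Poisson process of intensity $(1-2/d+o(1))n$, whose points belong to $S$ independently with a common probability at least $F_i(I)$. Both halves of the arc are occupied except with probability at most $2e^{-\sqrt d/2}$. Since $\bar\omega(t)=\mathbb E\,\omega(\mathrm{Bin}(2,t))$, this proves (2).

The function $\bar\omega$ is increasing and $2$-Lipschitz on $[0,1]$, and each $I$ holds at most $n\ell_s$ free young vertices in expectation. So in circle $i$ the free young vertices contribute at most
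$$O(d^{-1/2})pn+2n\operatorname{avg}_I\,(p-F_i(I))_++o(n)$$
to the sum in the lemma. If $I$ is the interval of $xK_c$, then
$$F_i(I)=P_cf_s^S(x)+P_cf_{s-1}^{S\cap V_{s-1}}(\bar x)-F_i'(I),$$
where the second term is absent in stage $0$. The correction $F'_i\ge0$ accounts for the vertices of $S$ anchored in $i$, so $\sum_i\operatorname{avg}_IF'_i(I)=p$. The means of the first two terms sum to $p$. Lemma 2.2 now gives $\sum_i\operatorname{avg}_I(p-F_i(I))_+\le2\xi dp+p$.

Finally, anchored vertices $v$ contribute at most $2pn$ over all circles, and old vertices contribute $o(n)$. Since $p\ge p_0$, all the errors are $O(\xi d|S|)$. ∎

**Lemma 5.4.** *If $p\ge p_0$, then $|E(S,\bar S)|\ge dp|\bar S|-O(\xi d|S|)$. If also $p\le\alpha/d$, then $|N'(S)|\ge\psi(|S|)-(\varepsilon'+O(\xi))d|S|$.*

*Proof.* For each $T$, the regions in (P4) partition the young vertices. The errors in (P4), summed over all $T$ and all regions, are therefore $O(k^rd^{2/3}|S|)=O(\xi d|S|)$. Since $|E(S,\bar S)|\ge\sum_i\sum_{v\notin S}Y_i(v)$, the first assertion follows from Lemma 5.3 with $\omega(y)=y$.

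Let $e_j$ be the elementary symmetric polynomials in $k$ variables, and put $\Phi=\sum_{j=1}^r(-1)^{j-1}e_j$. As $r$ is even, the Bonferroni inequalities give
$$\Phi(y)\le1-\prod_c(1-y_c)\le\Phi(y)+e_{r+1}(y)\qquad\text{for }y\in[0,1]^k.$$
The left inequality gives $|N'(S)|\ge\sum_v\Phi(y(v))$. Colors are shuffled independently, so $\hat{\mathbb E}\,\Phi(y(v))=\Phi(\tilde u(v))$. Also $\sum_c\tilde u_c(v)\le2\alpha$ and $\sum_{v,c}u_c(v)\le d|S|$, whence $\sum_ve_{r+1}(\tilde u(v))\le\varepsilon'd|S|$. By (P4) and the right inequality,
$$|N'(S)|\ge\sum_v\Big(1-\prod_c(1-\tilde u_c(v))\Big)-(\varepsilon'+O(\xi))d|S|.\tag{3}$$

Let $t_i(v)=\min\{2p-p^2,\ \hat{\mathbb E}\min(Y_i(v),1)\}$. The sum of $t_i(v)$ over one color is at most $2\alpha/k$. Together with independence of the circles, this gives $1-\tilde u_c(v)\le\exp(-\sum_{i\text{ of color }c}t_i(v))$. The function $1-e^{-t}$ is $1$-Lipschitz for $t\ge0$. By Lemma 5.3, the sum in (3) is thus at least
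$$(n-|S|)\big(1-e^{-dp+dp^2/2}\big)-O(\xi d|S|)\ge\psi(|S|)-(1+\alpha)|S|-O(\xi d|S|).$$
This proves the second assertion. ∎

### 5.3 Proof of Theorem 1.1

Parts 1, 4 and 5 are Theorem 4.1 and Lemma 4.4. Now let $S$ be arbitrary, with old part $S_0$ and young part $S_1$. By Lemma 3.2 and (P1), the set $S_0$ has at least $(d-602)|S_0|$ distinct guards as neighbors. By (P2), $N'(S_1)$ contains at most $600|S_1|$ guards. Hence
$$|N(S)|\ge d|S_0|+|N'(S_1)|-602|S|.\tag{4}$$

**Vertex expansion.** Suppose $|S|\le\alpha n/d$. We have $\psi(|S|)\le d|S_0|+\psi(|S_1|)$ and $d|S|\le(1+\alpha)\psi(|S|)$. Combining (4) with Lemma 5.2 or Lemma 5.4 gives
$$|N(S)|\ge\psi(|S|)-(\varepsilon'+O(\xi))d|S|\ge(1-\varepsilon/2)\psi(|S|).$$
A larger set contains a subset of size $\lfloor\alpha n/d\rfloor\ge(\alpha-2)n/d$. It therefore has at least $(1-\varepsilon/2)^2n\ge(1-\varepsilon)n$ neighbors. This proves part 3.

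**Edge expansion.** By symmetry assume $|S|\le n/2$. If $|S_1|\le p_0n$, then (4) and Lemma 5.2 give
$$|E(S,\bar S)|\ge|N(S)|-|S|\ge(1-O(\xi))d|S|.$$
Otherwise $|S_0|=O(n/B)=o(|S_1|)$. Adding $S_0$ to $S_1$ changes the cut by at most $d|S_0|$, so Lemma 5.4 gives $|E(S,\bar S)|\ge(1-O(\xi))d|S||\bar S|/n$. Part 2 follows with $\eta=1/(25r)$. ∎

**Tightness.** The cost is optimal by the observation of [DSV]: a new vertex needs $d$ new edges, and regularity then forces $d/2$ deletions. The two expansion bounds are matched by random sets in any graph.

**Proposition 5.5.** *Let $G$ be a loopless $d$-regular multigraph on $n\ge d^2$ vertices, and let $1\le\sigma\le n$. Some set of size $\sigma$ has at most $d\sigma(n-\sigma)/(n-1)$ outgoing edges, and some set of size $\sigma$ has at most $(1+2/d)^2\psi(\sigma)$ neighbors.*

*Proof.* Choose a uniform set $S$ of size $\sigma$. The first bound is the expected size of its cut. Put $t=\min\{1,\sigma/(n-d)\}\le(1+2/d)\sigma/n$. A given vertex lies in $N(S)$ with probability at most
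$$1-(1-t)^d\le1-e^{-dt}+dt^2e^{-dt}\le(1+2/d)(1-e^{-dt}).$$
Concavity of $1-e^{-dt}$ gives the second bound. ∎

## 6 Open Questions

**Lower-Order Terms.** Large $d$-regular graphs have edge expansion at most $d/2-\Omega(\sqrt d)$ [Alo97]. Can an explicit sequence achieve $d/2-O(\sqrt d)$ together with parts 1 and 3 of Theorem 1.1?

**Simple Graphs from the Start.** Our first two stages may have parallel edges. Can the same guarantees hold for a sequence of simple graphs beginning with $K_{d+1}$?

**Smaller Constants.** The degree threshold and the table are very large, although neither depends on $n$. Is there a construction with the same guarantees that is practical at the sizes of real networks?
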